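\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle#1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Critical well-posedness of weakly dispersive KP-II]{Critical well-posedness of the KP--Benjamin--Ono equation and other weakly dispersive KP-II equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $2/3<\alpha\le 4/3$, the KP-II equation on $\R^2$ with dispersion $|D_x|^\alpha\partial_x$ is shown to be locally well-posed in $H^{s,0}$ down to and including the scaling exponent $s=1-3\alpha/4$. The solutions are global when the critical norm is small. For the KP--Benjamin--Ono equation, $\alpha=1$, the range $s>7/4$ of \cite{LPS} becomes $s\ge1/4$.
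\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{eq:kp}
\begin{cases}
\partial_tu-|D_x|^\alpha\partial_xu+\partial_x^{-1}\partial_y^2u+\partial_x(u^2)/2=0,\\
u(0,x,y)=\phi(x,y),
\end{cases}
\end{equation}
for a real function $u$ on $\R\times\R^2$. The case $\alpha=2$ is the KP-II equation. The case $\alpha=1$ is the KP--Benjamin--Ono equation, a model for weakly two-dimensional internal waves in deep water \cite{AS}.

Solutions are mapped to solutions by
\[
u(t,x,y)\mapsto\lambda^\alpha u(\lambda^{1+\alpha}t,\lambda x,\lambda^{1+\alpha/2}y),\qquad \lambda>0.
\]
This scaling preserves the $\dot H^{s_c,0}$ norm, where $s_c=1-3\alpha/4$. The flow formally conserves
\[
\int_{\R^2}u^2\,dxdy\quad\text{and}\quad
\int_{\R^2}\frac12(|D_x|^{\alpha/2}u)^2-\frac12(\partial_x^{-1}u_y)^2-\frac16u^3\,dxdy.
\]
The second quantity has no sign, and the first is supercritical if $\alpha<4/3$.

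For $\alpha>4/3$ the problem is semilinear. Bourgain \cite{Bo} solved KP-II globally in $L^2$. Hadac \cite{Ha} reached every $s>s_c$ for $4/3<\alpha\le2$, and Hadac, Herr and Koch \cite{HHK} treated the critical space for $\alpha=2$. Much less is known for weaker dispersion. Linares, Pilod and Saut \cite{LPS} showed that for $\alpha<4/3$ the flow map is not $C^2$ in any anisotropic Sobolev space. They proved local well-posedness for $\phi\in H^{s,0}$ with $s>2-\alpha/4$ and $\partial_x^{-1}\phi_y\in L^2$. For $\alpha=1$, Harrop-Griffiths and Marzuola \cite{HM} constructed global solutions from small data that are regular and spatially localized. To our knowledge, the range between $s_c$ and $2-\alpha/4$ has remained open, as has global existence for small data without weights.

We settle both questions for $2/3<\alpha\le4/3$. The data are real, and
\[
\norm{\phi}_{H^{s,0}}=\norm{\jb\xi^s\widehat\phi(\x i,\eta)}_{L^2},\qquad
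\norm{\phi}_{\dot H^{s,0}}=\norm{|\xi|^s\widehat\phi(\xi,\eta)}_{L^2}.
\]
By a \emph{smooth solution} on a compact interval $I$ we mean a solution $u\in C(I;H^{\infty,0})$ of the Duhamel equation with $u,u_x\in L^4(I;L^\infty)$. Such solutions exist locally and are unique (Lemma \ref{lem:smooth}).

\begin{theorem}\label{thm}
Let $2/3<\alpha\le4/3$ and $s\ge s_c$.

(a) Every point of $H^{s,0}$ has a neighbourhood $B$ and a time $T>0$ with the following properties. For $\phi\in B\cap H^{\infty,0}$ the smooth solution of \eqref{eq:kp} exists on $[-T,T]$. The map $\phi\mapsto u$ has a unique continuous extension $B\to C([-T,T];H^{s,0})$. For data in $B$ and $|t|\le T$,
\begin{equation}\label{eq:bounds}
\norm{u(t)}_{H^{s,0}}\le C\norm{\phi}_{H^{s,0}},\qquad
\norm{u_1(t)-u_2(t)}_{\dot H^{-1/2,0}}\le C\norm{\phi_1-\phi_2}_{\dot H^{-1/2,0}},
\end{equation}
with $C=C(\alpha,s)$. If $s>s_c$, then $B$ may be any ball about the origin, with $T$ depending on its radius.

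(b) There is $\epsilon_0=\epsilon_0(\alpha,s)>0$ such that these properties hold for every $T$ when
\[
B=\{\phi\in H^{s,0}:\norm{\phi}_{\dot H^{s_c,0}}<\epsilon_0\}.
\]
\end{theorem}

Uniqueness is thus asserted among limits of smooth solutions.

We estimate differences at negative regularity, following Guo's note \cite{Guo} on KP-I, which builds on \cite{IKT}; see also \cite{KSS}. In that note, estimates with the factor $N_{\min}^{-1/2}$, where $N_{\min}$ is the lowest $x$-frequency, are proved in spaces that tolerate the non-perturbative low--high interaction. They give a priori bounds through a commutator, and they control differences at negative regularity, down to $-1/2$. Our estimate of this type is Proposition \ref{prop:tri}. Summing over the short time intervals of \cite{Guo} would lose derivatives, so we remove the low--high interaction by a change of phase in each Galilean sector instead.

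Several other ideas are borrowed. The change of phase descends from Tao's gauge transform \cite{Tao}, its paradifferential form in \cite{HIKK}, and the parametrices of \cite{RT,KST}. The decomposition into sectors follows \cite{KL}, and the lateral norms follow \cite{BIKT}. Strong non-resonance is exploited as in \cite{MV}. The square summation at regularity $-1/2$ is modelled on \cite{HHK}.

\medskip
\noindent{\bf Notations.}

$\bullet$ Write $z=(x,y)$, $\zeta=(\xi,\eta)$, $\rho=\eta/\xi$ and $\omega(\zeta)=\xi|\xi|^\alpha-\eta^2/\xi$. Set $W(t)=e^{it\omega(D)}$ and $\cL=\partial_t-i\omega(D)$. The \emph{spectrum} of a function is the support of its Fourier transform in $z$. The letters $N,K$ denote elements of $2^\Z$.

$\bullet$ We fix
\[
\kappa=\tfrac18(\tfrac12-s_c)\in(0,\tfrac1{16}],\qquad \ep=\kappa/10,\qquad q=4/\ep,\qquad 1/p+1/q=1/2.
\]

$\bullet$ The function $\beta\in C_c^\infty(-2,2)$ is even and equals $1$ on $[-1,1]$. The operators $P_N$ and $Q_{\le L}$ have symbols $\beta(\xi/N)-\beta(2\xi/N)$ and $\beta((\tau-\omega)/L)$, and $Q_{>L}=1-Q_{\le L}$.

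$\bullet$ A \emph{sector} is a pair $\theta=(N,c)$ with $c\in N^{\alpha/2}\Z$. Take $\beta_1\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. The symbol of $P_\theta$ is that of $P_N$ times $\beta_1((\rho-c)/N^{\alpha/2})$. For the sector $(1,0)$ we use the sets
\[
\Gamma_0=\{\tfrac12\le|\xi|\le2,\ |\rho|\le1\},\qquad
\Gamma=\{\tfrac14\le|\xi|\le4,\ |\rho|\le2\}.
\]

$\bullet$ Equation \eqref{eq:kp} keeps its form in the Galilean coordinates $x_c=x+cy-c^2t$, $y_c=y-2ct$. For $a\in\{0,\kappa\}$ put
\begin{align*}
\norm v_{LS}&=\sup_{c\in\R}\jb c^{1-\ep}\norm v_{L^q_{x_c}L^p_{t,y}},\\
\norm v_Y&=\norm v_{L^\infty_tL^2_z}+\norm v_{L^p_xL^q_{t,y}}+\norm v_{LS},\\
\norm v_{X^a}&=\sup_{h>0}\,(h^{1/2}+h^{1-a})^{-1}\norm{v(t+h)-W(h)v(t)}_{L^2_{t,z}}.
\end{align*}
The space $S$ consists of the $v\in L^2(\R^3)$ with spectrum in $\Gamma$ and $\norm v_S=\norm v_Y+\norm v_{X^\kappa}<\infty$. For a bounded interval $I$, $\norm R_{\cN(I)}$ is the supremum of $|\int R\bar\varphi\,dtdz|$ over $\norm\varphi_S\le1$ with $\varphi=0$ for $t\notin I$. These norms are invariant under conjugation and translations in $z$.

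$\bullet$ The \emph{coordinates of $\theta=(N,c)$} are $(N^{1+\alpha}t,Nx_c,N^{1+\alpha/2}y_c)$. If $v$ equals $N^{1+\alpha/4}v'$ in these coordinates, then $\norm v_{S_\theta}=\norm{v'}_S$. We define $Y_\theta$, $LS_\theta$ and the dual norm $\cN_\theta(I)$ accordingly. Passing to the coordinates of a sector translates the lattices $K^{\alpha/2}\Z$. This is harmless, since only their spacing is used.

$\bullet$ For a weight $\varpi:2^\Z\to(0,\infty)$,
\[
\norm u_{F_N(I)}^2=\sum_{\theta=(N,c)}\norm{1_IP_\theta u}_{S_\theta}^2,\qquad
\norm u_{F^\varpi(I)}^2=\sum_N\varpi(N)^2\norm u_{F_N(I)}^2,
\]
and $\norm\phi_{H^\varpi}^2=\sum_N\varpi(N)^2\norm{P_N\phi}_{L^2}^2$.

$\bullet$ If the $v_j$ are supported in disjoint time intervals $J_j$, then
\begin{equation}\label{eq:sum}
\Big\|\sum v_j\Big\|_Y^p\les\sum\norm{v_j}_Y^p,\qquad
\Big\|\sum v_j\Big\|_S^2\les\sum\norm{v_j}_S^2.
\end{equation}
For $Y$ this is Minkowski's inequality, as $2<p<q$. For $X^\kappa$, each time lies in at most two of the sets $J_j\cup(J_j-h)$.

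$\bullet$ Since $Q_{>L}v=\int L\check\beta(Lh)(v(t)-W(h)v(t-h))\,dh$, we have
\begin{equation}\label{eq:mod}
\norm{Q_{>L}v}_{L^2}\les(L^{-1/2}+L^{-1+a})\norm v_{X^a}.
\end{equation}

\section{Bilinear and trilinear estimates}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:tri}
Let $\theta_2=(N_2,c_2)$ with $N_2\sim1$, and let $v_2\in S_{\theta_2}$ and $v_3\in S$ vanish for $t\notin I$. Let $V=\sum V_\theta$, where $V_\theta\in S_\theta$ and the sum is over $\theta=(K,c)$ with $K\les1$. Put $b_\theta=K^{-1/2}(K+\jb c^{-1})$.

(a) We have
\[
\Big|\int Vv_2v_3\Big|\les\min(1,|I|)^{1/8}\jb{c_2}^{-9/8}
\Big(\sum_\theta b_\theta^2\norm{V_\theta}_{S_\theta}^2\Big)^{1/2}\norm{v_2}_{S_{\theta_2}}\norm{v_3}_S.
\]

(b) In the norms of $v_2,v_3$ one may replace $X^\kappa$ by $X^0$, provided $b_\theta$ is replaced by $K^{-\kappa}b_\theta$.
\end{proposition}

Since $b_\theta\les K^{-1/2}$, a change of coordinates gives the following consequence. If $v_j\in S_{\theta_j}$ vanish for $t\notin I$, $N_2\sim N_3\sim N$, and $V$ involves only $K\les N$, then
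\begin{equation}\label{eq:tri}
\Big|\int Vv_2v_3\Big|\les\frac{\min(1,|I|N^{1+\alpha})^{1/8}N^{s_c-1/2}}{\jb{(c_2-c_3)/N^{\alpha/2}}^{9/8}}
\Big(\sum_\theta K^{-1}\norm{V_\theta}_{S_\theta}^2\Big)^{1/2}\prod_{j=2}^3\norm{v_j}_{S_{\theta_j}}.
\end{equation}

The proof rests on two lemmas. The first needs no assumption on spectra.

\begin{lemma}\label{lem:bil}
If $\theta_1=(K,c_1)$, $\theta_2=(N,c_2)$ and $K\les N$, then
\[
\norm{v_1v_2}_{L^2}\les N^{\frac12-\frac\alpha4}\Big(\frac KN\Big)^{\frac12+\frac\alpha4-\ep}
\Big\langle\frac{c_1-c_2}{N^{\alpha/2}}\Big\rangle^{-1+\ep}\norm{v_1}_{Y_{\theta_1}}\norm{v_2}_{LS_{\theta_2}}.
\]
\end{lemma}

\begin{proof}
We may assume $\theta_2=(1,0)$. Rescaling gives
\[
\norm{v_1}_{L^p_{x_{c_1}}L^q_{t,y}}\le K^{\frac12+\frac\alpha4-(1+\frac{3\alpha}2)/q}\norm{v_1}_{Y_{\theta_1}},
\]
and $(1+3\alpha/2)/q\le\ep$. Now use H\"older's inequality with $v_2\in L^q_{x_{c_1}}L^p_{t,y}$.
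\end{proof}

\begin{lemma}\label{lem:Q}
If $v$ has spectrum in $\Gamma$, then
\[
\norm{Q_{\le L}v}_Y\les(1+L^{-2})\norm v_Y,\qquad
\norm{Q_{\le L}v}_{LS}\les(1+L^{-2})^\ep\norm v_{LS}.
\]
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\{\xi\ne0\})$ equal to $1$ on $\Gamma$. The operator $Q_{\le L}\chi(D)$ has kernel $L\check\beta(Lt)W(t)\check\chi$. Its $L^1$ norm is $O(1+L^{-2})$, because $\norm{W(t)\check\chi}_{L^1}\les\jb t^2$. This proves the first bound, and the same bound on $L^4(\R^3)$. By interpolation, the second bound follows once we show uniform boundedness on $L^\infty_{x_c}L^2_{t,y}$.

In the coordinates $(t,x_c,y_c)$ the symbol is $\beta((\tau-\omega(\xi,\eta))/L)\chi(\xi,\eta+c\xi)$. On its support,
\[
\partial_\xi\omega=(\alpha+1)|\xi|^\alpha+\eta^2/\xi^2\sim\jb c^2,\qquad|\partial_\xi^2\omega|\les\jb c^2.
\]
Put $\ell=\min(\jb c^{-1},L\jb c^{-2})$. For fixed $(\tau,\eta)$, the symbol is supported in a $\xi$-set of measure $O(\ell)$, and its $k$th $\xi$-derivative is $O(\ell^{-k})$ for $k\le2$. Its inverse transform in $\xi$ is therefore $O(\ell\jb{\ell x_c}^{-2})$, uniformly in $(\tau,\eta)$. Minkowski's inequality and Plancherel's theorem in $(t,y_c)$ finish the proof.
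\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tri}]
Normalize $v_2,v_3$ to have norm one. With $f(\xi)=\xi|\xi|^\alpha$, the resonance function is
\begin{equation}\label{eq:res}
\begin{split}
\Omega(\zeta,\zeta')&=\omega(\zeta+\zeta')-\omega(\zeta)-\omega(\zeta')\\
&=\big[f(\xi+\xi')-f(\xi)-f(\xi')\big]+\frac{\xi\xi'}{\xi+\xi'}(\rho-\rho')^2.
\end{split}
\end{equation}
The two summands have the same sign. Let $\zeta_1+\zeta_2+\zeta_3=0$, with the $\zeta_j$ in the spectra of $V_\theta,v_2,v_3$. Then $|\Omega(\zeta_1,\zeta_3)|\gtrsim K\jb c^2$. Moreover
\[
|\rho_1-\rho_2|/|\xi_3|=|\rho_2-\rho_3|/|\xi_1|=|\rho_3-\rho_1|/|\xi_2|.
\]
So we may discard all $\theta$ except those with
\begin{equation}\label{eq:geom}
\jb{c-c_2}\sim\jb c,\qquad\jb{c_2}\les1+K\jb c\les\jb c.
\end{equation}
Let $L=L_\theta$ be a small multiple of $K\jb c^2$. The three modulations cannot all be at most $2L$, so
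\begin{align*}
\int V_\theta v_2v_3&=\int Q_{>L}V_\theta\cdot v_2v_3+\int Q_{\le L}V_\theta\cdot v_2\cdot Q_{>L}v_3
+\int Q_{\le L}V_\theta\cdot Q_{>L}v_2\cdot Q_{\le L}v_3\\
&=:I_\theta+II_\theta+III_\theta.
\end{align*}

Since $L\gtrsim K^{1+\alpha}$, \eqref{eq:mod} in the coordinates of $\theta$ and \eqref{eq:geom} give
\[
\norm{Q_{>L}V_\theta}_{L^2}\les L^{-1/2}\norm{V_\theta}_{S_\theta}\les\jb{c_2}^{-1}b_\theta\norm{V_\theta}_{S_\theta}.
\]
These functions have boundedly overlapping spectra. Lemma \ref{lem:bil} and Bernstein's inequality give $\norm{v_2v_3}_{L^2}\les\min(\jb{c_2}^{-1+\ep},|I|^{1/2})$. By Cauchy--Schwarz, $\sum I_\theta$ obeys the bound in (a).

For $j=2,3$, \eqref{eq:mod} gives
\[
\norm{Q_{>L}v_j}_{L^2}\les\min(|I|^{1/2},K^{-1+\kappa}\jb c^{-1})
\les\min(1,|I|)^{1/8}K^{-1+\kappa}\jb c^{-3/4}.
\]
By Lemma \ref{lem:Q}, $\norm{Q_{\le L}V_\theta}_{Y_\theta}\les\norm{V_\theta}_{S_\theta}$ and $\norm{Q_{\le L}v_3}_{LS}\les K^{-2\ep}$. Lemma \ref{lem:bil} and \eqref{eq:geom} now yield
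\begin{align*}
|II_\theta|+|III_\theta|&\les\min(1,|I|)^{1/8}K^{-\frac12+\frac\alpha4+\kappa-3\ep}\jb c^{-\frac74+\ep}\norm{V_\theta}_{S_\theta}\\
&\les\min(1,|I|)^{1/8}\jb{c_2}^{-9/8}\Big(K^{\frac\alpha4+\kappa-3\ep}\jb c^{-\frac58+\ep}\Big)b_\theta\norm{V_\theta}_{S_\theta}.
\end{align*}
The factor in large parentheses is square summable over $c\in K^{\alpha/2}\Z$ and $K\les1$. This proves (a). With $X^0$ in place of $X^\kappa$, the only change is that $K^{-1+\kappa}$ becomes $K^{-1}$. This proves (b).
\end{proof}

\section{Linear estimates}\label{sec:lin}

In this section $u_1,u_2$ are smooth solutions on $I=[0,T']$, and all space-time functions are restricted to $I$. We assume that for $i=1,2$
\begin{equation}\label{eq:H}
\norm{u_i}_{F_K(I)}\le AK^{-1/2+7\kappa}\quad(K\le1),\qquad
\sum_{K\ge1}\norm{u_i}_{F_K(I)}^2\le A^2.
\end{equation}
Put $U=(u_1+u_2)/2$ and $G=(u_1^2+u_2^2)/4$, so that $\cL U=-\partial_xG$. Let $\psi(\zeta)=\beta(200|\zeta|)$. All constants are independent of $I$.

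\begin{proposition}\label{prop:lin}
Let $A$ be sufficiently small and $V=\psi(D)U$. Suppose that $v\in C(I;L^2)$ has spectrum in $\Gamma_0$, that $\cL v\in L^1(I;L^2)$, and that $\cL v+V\partial_xv=R$. Then
\[
\norm{1_Iv}_S\les\norm{v(0)}_{L^2}+\norm R_{\cN(I)}.
\]
\end{proposition}

We need three lemmas. For $g:I\to L^2$ set
\[
\norm g_{V^2}=\sup_t\norm{g(t)}_{L^2}+\sup_{t_0<t_1<\cdots}\Big(\sum_j\norm{g(t_{j+1})-g(t_j)}_{L^2}^2\Big)^{1/2}.
\]
We use the embedding $V^2\subset U^p$ for $p>2$ \cite[Section 2]{HHK}. It says that a right-continuous $g$ equals $\sum\lambda_kg_k$, where $\sum|\lambda_k|\les\norm g_{V^2}$ and each $g_k$ is a step function $\sum1_{J_j}f_j$ with $\sum\norm{f_j}_{L^2}^p\le1$.

\begin{lemma}\label{lem:osc}
Fix an open set $O\Subset\{\xi\ne0\}$ and a compact set $\Sigma\subset O$. Write $X=(t,z)$. Let $a(X,\zeta)$ vanish for $\zeta\notin\Sigma$, and let $\Phi(X,\zeta)$ be real. Assume that for $\zeta\in O$ and $|k|\le20$
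\[
|\partial_\zeta^ka|\le1,\qquad|\partial_\zeta^k\Phi(X,\zeta)-\partial_\zeta^k\Phi(X',\zeta)|\le\delta_0|X-X'|,
\]
with $\delta_0$ small. Then
\[
\cT g(X)=\frac1{2\pi}\int e^{i(z\cdot\zeta+t\omega(\zeta)+\Phi(X,\zeta))}a(X,\zeta)g(t,\zeta)\,d\zeta
\]
satisfies $\norm{\cT g}_Y\les\norm g_{V^2}$ for right-continuous $g$.
\end{lemma}

\begin{proof}
By \eqref{eq:sum} and $V^2\subset U^p$, we may take $g$ independent of $t$. Write $X-X'=\lambda(t_*,z_*)$ with $|(t_*,z_*)|=1$. The kernel of $\cT\cT^*$ is an oscillatory integral with parameter $\lambda$ and phase
\[
z_*\cdot\zeta+t_*\omega(\zeta)+O_{C^{20}}(\delta_0).
\]
If $|t_*|$ is small, the gradient of the phase is bounded below. Otherwise its Hessian is nondegenerate, since $\det\nabla^2\omega=-2\alpha(\alpha+1)|\xi|^{\alpha-2}$. By stationary phase the kernel is $O(\jb{X-X'}^{-1})$.

The vectors $(1,-\nabla\omega(\zeta))$, $\zeta\in O$, are uniformly transversal to the planes $\{t=\mathrm{const}\}$ and $\{x_c=\mathrm{const}\}$. Indeed,
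\[
(-c^2,1,c)\cdot(1,-\nabla\omega)=-(\alpha+1)|\xi|^\alpha-(\rho-c)^2\sim-\jb c^2.
\]
If $X,X'$ lie in one such plane, then $|z_*+t_*\nabla\omega|\gtrsim1$, and the kernel is $O(\jb{X-X'}^{-4})$. By Schur's test, $\cT$ maps into $L^2$ of that plane with its area measure. On $\{x_c=\mathrm{const}\}$ this measure is comparable to $\jb c^2dtdy$. Hence
\[
\norm{\cT g}_{L^\infty_tL^2_z}+\jb c\norm{\cT g}_{L^\infty_{x_c}L^2_{t,y}}\les\norm g_{L^2}.
\]
With $x$ as the evolution variable, we have an $L^2$ bound and an $L^1\to L^\infty$ bound $|x-x'|^{-1}$. The non-endpoint Strichartz theorem \cite{KT} gives bounds in $L^r_xL^{\tilde r}_{t,y}$ for $1/r+1/\tilde r=1/2$, $r>2$. These include $L^p_xL^q_{t,y}$ and $L^4$. Interpolating $L^4$ with $L^\infty_{x_c}L^2_{t,y}$ gives the $LS$ bound.
\end{proof}

We also have $\int\norm{g(t+h)-g(t)}_{L^2}^2dt\les h\norm g_{V^2}^2$. Taking $\Phi=0$, we obtain for $v$ with spectrum in $\Gamma$, on any bounded interval $J\ni t_0$,
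\begin{equation}\label{eq:free}
\norm{1_Jv}_S\les\norm{W(-t)v}_{V^2}\les\norm{v(t_0)}_{L^2}+\norm{\cL v}_{L^1(J;L^2)}.
\end{equation}

Call a symbol $\fm$ \emph{admissible} if it is supported in $|\zeta|\le1/100$ and, in the variables $(\xi,\rho)$,
\[
|(\xi\partial_\xi)^j(\jb\rho\partial_\rho)^l\fm|\les_{j,l}1.
\]
The symbol $\psi$ is admissible. On a sector with $K\les1$, an admissible symbol has bounded derivatives in the coordinates of that sector, so it acts by convolution with a kernel bounded in $L^1$. Let $V$ be a spatial translate of $\fm(D)U$. Bernstein's inequality, Lemma \ref{lem:bil} and Cauchy--Schwarz in $c$ give
\begin{equation}\label{eq:V}
\norm V_{F_K(I)}\les AK^{-\frac12+7\kappa},\quad
\norm{P_KV}_{L^\infty}\les AK^{7\kappa},\quad
\norm{P_KV\cdot g}_{L^2}\les AK^{6\kappa}\norm g_Y.
\end{equation}
The middle bound uses only the support and boundedness of $\fm$. None of the three requires $A$ to be small.

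\begin{lemma}\label{lem:G}
If $\jb\rho^2\fm$ is admissible, then
\[
\norm{\fm(D)G}_{L^\infty}\les A^2,\qquad
\Big|\int\fm(D)G\cdot g_1g_2\Big|\les A^2\norm{g_1}_Y\norm{g_2}_Y.
\]
\end{lemma}

\begin{proof}
It suffices to treat $u^2$ with $u=u_i$. Split $\fm=\sum_{\Delta\ge1}\fm_\Delta$ smoothly into dyadic pieces with $\jb\rho\sim\Delta$. After dilating $\eta$ by $\Delta$, the symbol $\Delta^2\fm_\Delta$ satisfies Mikhlin's conditions uniformly. In particular $P_K\fm(D)$ has a kernel bounded in $L^1$.

For $K\le1$, put $u_<=P_{\le K/16}u$ and $u_>=u-u_<$. Bernstein's inequality and \eqref{eq:H} give, at each time,
\[
\norm{P_K\fm(D)u^2}_{L^\infty}\les K^{1/2}\norm{u_<}_{L^2_yL^\infty_x}\norm{u_>}_{L^2}+K\norm{u_>}_{L^2}^2\les A^2K^{14\kappa}.
\]
Summing in $K$ proves the first bound.

A Calder\'on--Zygmund operator $\mathcal C$ has the sparse bound $|\mathcal Cf|\les\sum_Q(|Q|^{-1}\int_Q|f|)1_Q$, where the cubes contain disjoint subsets of comparable measure \cite{Le}. Hence $\int|\mathcal Cf||g|\les\int Mf\,Mg$, with $M$ the Hardy--Littlewood maximal function. Let $M_\Delta$ be the maximal function in $z$ over dilates of the ellipse $x^2+\Delta^2y^2\le1$, and let $\cM f=(M_\Delta|f|^2)^{1/2}$. It follows that
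\begin{equation}\label{eq:sparse}
\Big|\int\fm_\Delta(D)u^2\cdot g_1g_2\Big|\les\Delta^{-2}\norm{\cM u\,\cM g_1}_{L^2}\norm{\cM u\,\cM g_2}_{L^2}.
\end{equation}

The operator $M_\Delta$ is bounded on $L^r_{x_c}L^{\tilde r}_{t,y}$ for $1<r,\tilde r<\infty$, uniformly in $c$ and $\Delta$. Indeed, a substitution $y\mapsto a_1y+a_2x_c$ turns the ellipses into discs and multiplies the norm by a constant. The maximal function over discs is dominated by the composition of the maximal functions in $y$ and in $x_c$. The first is bounded on $L^{\tilde r}_{t,y}$, and the second is bounded on $L^r_{x_c}L^{\tilde r}_{t,y}$ by the Fefferman--Stein inequality \cite{FS}.

As $p,q>2$, the proof of Lemma \ref{lem:bil} therefore applies to $\cM v_1\,\cM v_2$. Since $\cM$ is subadditive, Cauchy--Schwarz in $c$ gives
\[
\norm{\cM u\,\cM g}_{L^2}\les\Big(\sum_{K\le1}K^{\frac12-\ep}\norm u_{F_K(I)}+\sum_{K>1}K^{-\frac\alpha2+\ep}\norm u_{F_K(I)}\Big)\norm g_Y\les A\norm g_Y.
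\]
Insert this in \eqref{eq:sparse} and sum in $\Delta$.
\end{proof}

\begin{lemma}\label{lem:X}
Let $V=\fm(D)U$ with $\fm$ admissible. Suppose that $v$ has spectrum in $\Gamma$ and $\cL v=k*_z(Vg)+R$ on an interval $J\subset I$, with $\norm k_{L^1}\les1$. Put $r=\norm{1_Jv}_{L^\infty L^2}+\norm R_{\cN(J)}$. Then
\[
\norm{1_Jv}_{X^0}\les r+A\norm{1_Jg}_Y.
\]
If $g$ also has spectrum in $\Gamma$, then
\[
\norm{1_Jv}_{X^\kappa}\les r+A(\norm{1_Jg}_Y+\norm{1_Jg}_{X^0}).
\]
\end{lemma}

\begin{proof}
Fix $h>0$. The times for which exactly one of $t,t+h$ lies in $J$ contribute $O(h^{1/2}r)$. Test the remaining part against $\varphi_0$, where $\norm{\varphi_0}_{L^2}=1$, the spectrum of $\varphi_0$ is in $\Gamma$, and $\varphi_0$ is supported in $J\cap(J-h)$. By Duhamel's formula the result is $\int\cL v\cdot\bar\varphi$, where
\[
\varphi(t)=\int_0^hW(\sigma-h)\varphi_0(t-\sigma)\,d\sigma.
\]
This function is supported in $J$, with $\norm\varphi_{L^2}\le h$ and $\norm{\cL\varphi}_{L^2}\le2$. The inequality $\norm f_{V^2}^2\les\norm f_{L^2}\norm{\partial_tf}_{L^2}$ and \eqref{eq:free} give $\norm\varphi_S\les h^{1/2}$.

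Thus $R$ contributes $O(h^{1/2}r)$. By \eqref{eq:V}, $P_KV$ contributes $O(AhK^{6\kappa}\norm{1_Jg}_Y)$. Summing in $K$ proves the first bound, and the second for $h\le1$. For $h>1$, use this estimate only for $K\le h^{-1/2}$. For larger $K$, Proposition \ref{prop:tri}(b) bounds the contribution by
\[
Ah^{1/2}K^{-1+6\kappa}(\norm{1_Jg}_Y+\norm{1_Jg}_{X^0}).
\]
Both sums in $K$ produce the factor $h^{1-3\kappa}\le h^{1-\kappa}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
By \eqref{eq:free}, $\norm{1_Iv}_S$ is finite, so errors of size $O(A\norm{1_Iv}_S)$ can be absorbed. By \eqref{eq:V}, $\norm{\beta(D_x/\delta)V}_{L^1(I;L^\infty)}\le A$ for small $\delta=\delta(I)$. Moving this part of $V\partial_xv$ into $R$, we may replace $\psi$ by $\psi(\zeta)(1-\beta(\xi/\delta))$. The new symbol is even and admissible, uniformly in $\delta$.

For $1\le j\le5$, let $\Gamma_j\subset\Gamma$ be the closed $j/100$-neighbourhood of $\Gamma_0$. Choose real $\chi_j\in C_c^\infty(\operatorname{int}\Gamma_j)$ equal to $1$ on $\Gamma_{j-1}$. Note that $R$ has spectrum in $\Gamma_1$.

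\emph{Step 1: the phase.} For $\zeta\in\Gamma_2$ define
\[
\Psi(t,z,\zeta)=\mu(\zeta,D)U(t,z),\qquad
\mu(\zeta,\zeta')=\frac{(\xi+\xi')\psi(\zeta')}{\Omega(\zeta,\zeta')}.
\]
By \eqref{eq:res}, $\Omega=\xi'd$ with
\[
d=\frac{f(\xi+\xi')-f(\xi)}{\xi'}-|\xi'|^\alpha+\frac\xi{\xi+\xi'}(\rho-\rho')^2\sim\jb{\rho'}^2.
\]
Hence $\jb{\rho'}^2\xi'\partial_\zeta^k\mu$ is admissible in $\zeta'$ for every $k$. In particular $\zeta'\partial_\zeta^k\mu$ is admissible and $\omega(\zeta')\partial_\zeta^k\mu$ is bounded.

Since $U$ and $\mu$ are real, $\operatorname{Re}\Psi$ comes from the even part of $\mu$ in $\zeta'$. Under $\zeta'\mapsto-\zeta'$ the quantities $\rho'$ and $|\xi'|^\alpha$ are unchanged, so $(\xi+\xi')/d$ and its $\zeta$-derivatives change by $O(|\xi'|)$. The even part of $\partial_\zeta^k\mu$ is therefore bounded. Using $\cL U=-\partial_xG$, \eqref{eq:V} and Lemma \ref{lem:G}, we conclude that
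\begin{equation}\label{eq:Psi}
|\partial_\zeta^k\operatorname{Re}\Psi|+|\partial_\zeta^k\nabla_{t,z}\Psi|\les_kA.
\end{equation}
So Lemma \ref{lem:osc} applies, with $\Phi=\operatorname{Im}\Psi$, to
\[
\cT(t)g=\frac1{2\pi}\int e^{i(z\cdot\zeta+t\omega(\zeta))}e^{\Psi(t,z,\zeta)}\chi_1(\zeta)g(\zeta)\,d\zeta.
\]

\emph{Step 2: the error.} Let $\tilde\omega=\chi_5\omega$, and let $k$ be the Schwartz kernel of $\tilde\omega(D)$. For $g$ independent of time, put
\[
\cE g=(\partial_t-i\tilde\omega(D))\cT g+\partial_x(V\cT g).
\]
Write $\Psi_h=\Psi(t,z-h,\zeta)-\Psi(t,z,\zeta)$. Then $\cE$ is obtained from $\cT$ by inserting the factor
\begin{multline*}
\big\{\Psi_t-i[\omega(\zeta+D)-\omega(\zeta)]\Psi+V_x+i\xi V\big\}\\
+V\Psi_x-i\int k(h)e^{-ih\cdot\zeta}(e^{\Psi_h}-1-\Psi_h)\,dh
\end{multline*}
in the integral. By the choice of $\mu$, the expression in braces equals $-\partial_x\mu(\zeta,D)G$. For the last term we use
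\[
e^{\Psi_h}-1-\Psi_h=\Psi_h^2\int_0^1(1-\sigma)e^{\sigma\Psi_h}d\sigma,\qquad
\Psi_h=-\int_0^1h\cdot\nabla_z\Psi(t,z-\sigma h,\zeta)\,d\sigma.
\]
By \eqref{eq:Psi}, the $\zeta$-derivatives of $e^{-ih\cdot\zeta}e^{\sigma\Psi_h}$ grow at most polynomially in $h$. We put this factor into the amplitude.

Next expand $\chi_2(\zeta)\zeta'\mu(\zeta,\zeta')$ in a Fourier series in $\zeta$. The coefficients satisfy the symbol bounds of Step 1 with rapidly decreasing constants. Thus $\cE$ is an absolutely convergent superposition of operators
\[
\fm(D)G\cdot\cT'\qquad\text{and}\qquad V_1V_2\cdot\cT'.
\]
Here $\cT'$ is as in Lemma \ref{lem:osc}, $\fm$ is as in Lemma \ref{lem:G}, and $V_1,V_2$ satisfy \eqref{eq:V}. For the first type we use Lemma \ref{lem:G}. For the second we use $\norm{V_1\varphi}_{L^2}\norm{V_2\cT'g}_{L^2}$. This gives
\begin{equation}\label{eq:E}
\Big|\int\bar\varphi\cdot\cE(t)g(t)\,dtdz\Big|\les A^2\norm\varphi_Y\norm g_{V^2}.
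\end{equation}

\emph{Step 3: the test functions.} Let $g$ be independent of time and $Z_j=\chi_j(D)\cT g$. Then
\[
\cL Z_4=-\chi_4(D)\partial_x(V\cT g)+\chi_4(D)\cE g,\qquad
\cL Z_2=-\chi_2(D)\partial_x(VZ_4)+\chi_2(D)\cE g.
\]
Apply the first bound of Lemma \ref{lem:X} to $Z_4$, and then the second to $Z_2$, using Lemma \ref{lem:osc} and \eqref{eq:E}. We find
\begin{equation}\label{eq:test}
\norm{1_J\chi_2(D)\cT g}_S\les\norm g_{L^2}\qquad\text{for every interval }J\subset I.
\end{equation}

\emph{Step 4: conclusion.} Put $\tilde v(t)=\cT(t)^*v(t)$. Since $V$ is real,
\[
\frac d{dt}\jb{\tilde v,g}=\jb{R,\chi_2(D)\cT g}+\jb{v,\cE g}.
\]
Integrate this over the intervals $J_j$ of a partition, taking $g=g_j$ on $J_j$ with $\sum\norm{g_j}_{L^2}^2=1$. The step function $\sum1_{J_j}g_j$ is bounded in $V^2$. By \eqref{eq:sum}, \eqref{eq:test} and \eqref{eq:E},
\begin{equation}\label{eq:V2}
\norm{\tilde v}_{V^2}\les\norm{v(0)}_{L^2}+\norm R_{\cN(I)}+A^2\norm{1_Iv}_Y.
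\end{equation}

Set $\Theta=\Psi(t,z,\zeta)+\overline{\Psi(t,z',\zeta)}$. The kernel of $\cT(t)\cT(t)^*-\chi_1^2(D)$ is
\[
\frac1{4\pi^2}\int_0^1\!\!\int e^{i(z-z')\cdot\zeta+\sigma\Theta}\,\Theta\,\chi_1^2\,d\zeta d\sigma.
\]
By \eqref{eq:Psi}, $\partial_\zeta^k\operatorname{Re}\Theta=O(A)$ and $\partial_\zeta^k\operatorname{Im}\Theta=O(A|z-z'|)$. Integration by parts bounds the kernel by $CA\jb{z-z'}^{-3}$. As $v=\chi_1^2(D)v$, we get
\[
|v|\le|\cT\tilde v|+CA\jb\cdot^{-3}*_z|v|.
\]
Lemma \ref{lem:osc} now gives $\norm{1_Iv}_Y\les\norm{\tilde v}_{V^2}$. Finally, Lemma \ref{lem:X} with $g=\partial_xv$ gives
\[
\norm{1_Iv}_{X^\kappa}\les\norm{1_Iv}_Y+\norm R_{\cN(I)}+A\norm{1_Iv}_S.
\]
Combine these two bounds with \eqref{eq:V2} and absorb the terms containing $A$.
\end{proof}

\section{Proof of Theorem \ref{thm}}

By the symmetry $(t,x)\mapsto(-t,-x)$ we consider only $t\ge0$. We first record the standard theory at high regularity.

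\begin{lemma}\label{lem:smooth}
For $\phi\in H^{\infty,0}$ there is a unique smooth solution, on a time interval depending only on $\norm\phi_{H^{3,0}}$. Two smooth solutions on $[0,T]$ that are bounded by $M$ in $H^{3,0}$ satisfy
\[
\norm{u_1-u_2}_{L^\infty L^2}\le C(T,M)\norm{u_1(0)-u_2(0)}_{L^2}.
\]
\end{lemma}

\begin{proof}
Apply the $L^4_tL^\infty_y$ estimate for the Schr\"odinger equation at each fixed $\xi$. This gives $\norm{W(t)P_N\phi}_{L^4L^\infty}\les N^{3/4}\norm{P_N\phi}_{L^2}$, and hence
\[
\norm{(u,u_x)}_{L^4L^\infty}\les\norm\phi_{H^{2,0}}+T^{3/4}\norm u_{L^4L^\infty}\norm u_{L^\infty H^{3,0}}.
\]
The usual energy inequalities in $x$, integrated in $y$, give for integers $k\ge0$
\[
\frac d{dt}\norm u_{H^{k,0}}^2\les_k\norm{u_x}_{L^\infty}\norm u_{H^{k,0}}^2,\qquad
\frac d{dt}\norm{u_1-u_2}_{L^2}^2\les\norm{\partial_x(u_1+u_2)}_{L^\infty}\norm{u_1-u_2}_{L^2}^2.
\]
Uniqueness and the difference bound follow. For existence, project the data and the nonlinearity to $|\xi|\le n$, and solve by contraction in $L^\infty L^2\cap L^4L^\infty$. The bounds above hold uniformly in $n$. The energy inequality for two approximations has an additional source of size $O(n^{-1})$ in $L^1L^2$, where $n$ is the smaller cutoff. So the approximations converge in $C_tL^2$, and by interpolation in every $C_tH^{k,0}$.
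\end{proof}

Fix $T>0$ and put
\[
m(N)=\min(1,T^{1/(1+\alpha)}N)^\kappa,\qquad\varpi_T(N)=N^{s_c}m(N).
\]
The theorem will follow from the next proposition, whose constants do not depend on $T$.

\begin{proposition}\label{prop:main}
Let $\Lambda\ge2$ and $I=[0,T']$ with $T'\le T$. Let $u,u_1,u_2$ be smooth solutions on $I$ whose $F^{\varpi_T}(I)$ norms are at most $A$, where $A$ is small depending on $\Lambda$.

(a) If $\varpi(N)\le\varpi(2N)\le\Lambda\varpi(N)$ for all $N$, then $\norm u_{F^\varpi(I)}\les\norm{u(0)}_{H^\varpi}$.

(b) If $\varpi(N)=N^{-1/2}$, then $\norm{u_1-u_2}_{F^\varpi(I)}\les\norm{u_1(0)-u_2(0)}_{H^\varpi}$.
\end{proposition}

\begin{proof}
In case (a) put $w=U=u$. In case (b) put $w=u_1-u_2$ and $U=(u_1+u_2)/2$, and assume $w(0)\in H^\varpi$. In both cases $\cL w\in L^1(I;H^\varpi)$, so $\norm w_{F^\varpi(I)}<\infty$ by \eqref{eq:free}. We have
\[
\cL w=-\partial_x\sum_{N_1,N_2}\gamma_{N_1,N_2}P_{N_1}U\cdot P_{N_2}w.
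\]
In case (b), $\gamma=1$. In case (a), $\gamma$ equals $1$, $1/2$ or $0$ according as $N_1<N_2$, $N_1=N_2$ or $N_1>N_2$. Put $a_N=\sum_{N'\sim N}\varpi_T(N')\norm U_{F_{N'}(I)}$, so that $\norm a_{\ell^2}\les A$. Note that $\min(1,|I|N^{1+\alpha})^{1/8}\le m(N)$.

Fix $\theta=(N,c)$ and pass to its coordinates, rescaling $U$ as a solution. Since $m(KN)\ge m(N)\min(1,K)^\kappa$, the hypothesis \eqref{eq:H} holds with $A/m(N)$ in place of $A$. Let $V=\psi(D)U$ in these coordinates and $v=P_\theta w$. Write
\[
\cL v+V\partial_xv=R^1_\theta+R^2_\theta+R^3_\theta.
\]
Here $R_\theta^2$ contains the terms with $N_2<N/16$, and $R_\theta^3$ those with $N_2>16N$.

If $m(N)=1$, Proposition \ref{prop:lin} gives
\begin{equation}\label{eq:sector}
\norm{1_IP_\theta w}_{S_\theta}\les\norm{P_\theta w(0)}_{L^2}+\sum_{j=1}^3\norm{R_\theta^j}_{\cN_\theta(I)}.
\end{equation}
If $m(N)<1$, then \eqref{eq:V} gives, in the coordinates of $\theta$,
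\[
\norm{V\partial_xv}_{L^1L^2}\les(TN^{1+\alpha})^{1/2}\frac A{m(N)}\norm{1_Iv}_S\les A\norm{1_Iv}_S.
\]
In that case \eqref{eq:sector} follows from Proposition \ref{prop:lin} with zero potential.

\emph{Low--high to high.} We stay in the coordinates of $\theta$, so $N_2\sim1$ and $N_1\les1$. Split $U=V+(1-\psi(D))U$. On all terms involving $V$ we have $\gamma=1$. Let $k$ be the kernel of $P_\theta\partial_x$, and let $w'=\sum_{1/16\le N_2\le16}P_{N_2}w$. The contribution of $V$ to $R_\theta^1$ is
\[
-[P_\theta\partial_x,V]w'=\int\!\!\int_0^1k(h)\,h\cdot\nabla V(z-\sigma h)\,w'(z-h)\,d\sigma dh.
\]
On a sector $\theta_1=(K,c_1)$ that meets the spectrum of $V$ we have $K\jb{c_1}\les1$. There the gradient costs $K\jb{c_1}$, and $K\jb{c_1}b_{\theta_1}\les K^{1/2}$. On a sector that meets the support of $1-\psi$ we have $K\jb{c_1}\gtrsim1$, so $b_{\theta_1}\les K^{1/2}$. Also
\[
\Big(\sum_{K\les1}K\norm U_{F_K}^2\Big)^{1/2}\les A/m(N).
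\]
The time factor in Proposition \ref{prop:tri}(a) cancels $1/m(N)$. In the original coordinates we obtain
\[
\norm{R_\theta^1}_{\cN_\theta(I)}\les A\sum_{\theta_2:\,N_2\sim N}\jb{(c-c_2)/N^{\alpha/2}}^{-9/8}\norm{1_IP_{\theta_2}w}_{S_{\theta_2}}.
\]
By Schur's test this gives the case $j=1$ of
\begin{equation}\label{eq:R}
\Big(\sum_\theta\varpi(N)^2\norm{R_\theta^j}_{\cN_\theta(I)}^2\Big)^{1/2}\les_\Lambda A\norm w_{F^\varpi(I)}.
\end{equation}

\emph{High--low to high.} In $R_\theta^2$ we have $N_1\sim N$ and $N_1>N_2$, so this term occurs only in case (b). Apply \eqref{eq:tri} with $w$ as the low-frequency factor. The derivative costs $N$, and Schur's test gives
\[
N^{-1/2}\Big(\sum_{\theta=(N,c)}\norm{R_\theta^2}_{\cN_\theta(I)}^2\Big)^{1/2}\les a_N\norm w_{F^\varpi(I)}.
\]
Square summation in $N$ gives \eqref{eq:R} for $j=2$.

\emph{High--high to low.} Let $R^3_{\theta,N_2}$ be the part of $R^3_\theta$ with a given $N_2$. Here $N_1\sim N_2$. Take test functions $\varphi_\theta$ with $\norm{\varphi_\theta}_{S_\theta}\le1$, and numbers $\lambda_\theta$ with $\sum|\lambda_\theta|^2\le1$. Apply \eqref{eq:tri} with the low-frequency factor
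\[
\sum_{\theta:\,N<N_2/16}\lambda_\theta N^{-1/2}\partial_xP_\theta\bar\varphi_\theta,
\]
and sum over the two high-frequency sectors by Schur's test. By duality,
\[
\Big(\sum_{\theta:\,N<N_2/16}N^{-1}\norm{R^3_{\theta,N_2}}_{\cN_\theta(I)}^2\Big)^{1/2}\les a_{N_2}N_2^{-1/2}\norm w_{F_{N_2}(I)}.
\]
In both cases $N^{1/2}\varpi(N)$ is nondecreasing. So for $j=3$ the left side of \eqref{eq:R} is at most
\[
C\sum_{N_2}a_{N_2}\varpi(N_2)\norm w_{F_{N_2}(I)}\les A\norm w_{F^\varpi(I)}.
\]

Combining \eqref{eq:sector} with \eqref{eq:R} and absorbing the terms containing $A$ proves (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Take $\Lambda=2^{s+3}$. For small $\epsilon_1=\epsilon_1(\alpha,s)$ consider the open set
\[
B_T=\big\{\phi\in H^{s,0}:\norm{|\xi|^{s_c}\min(1,T^{1/(1+\alpha)}|\xi|)^\kappa\widehat\phi}_{L^2}<\epsilon_1\big\}.
\]
The norm appearing here is equivalent to that of $H^{\varpi_T}$. By dominated convergence, each $\phi\in H^{s,0}$ lies in $B_T$ for small $T$. If $s>s_c$, this norm is at most $T^{\min(\kappa,s-s_c)/(1+\alpha)}\norm\phi_{H^{s,0}}$, so $B_T$ contains any given ball for small $T$. If $\norm\phi_{\dot H^{s_c,0}}<\epsilon_1$, then $\phi\in B_T$ for every $T$. It therefore suffices to prove the assertions of (a) on $[0,T]$ with $B=B_T$.

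Let $\phi\in B_T\cap H^{\infty,0}$, and suppose that the smooth solution exists on $[0,T_1]$ with $T_1\le T$. By \eqref{eq:free}, there is a partition of $[0,T_1]$ into intervals $[t_j,t_{j+1}]$ such that
\[
\norm u_{F^{\varpi_T}([t_j,t_{j+1}])}\le C\norm{u(t_j)}_{H^{\varpi_T}}+\epsilon_1.
\]
Suppose that $\norm u_{F^{\varpi_T}([0,t_j])}\le C_1\epsilon_1$. The triangle inequality then gives a bound $C_2\epsilon_1$ on $[0,t_{j+1}]$, with $C_2$ depending only on $C_1$. If $C_1$ is large and $\epsilon_1$ is small, Proposition \ref{prop:main}(a) with $\varpi=\varpi_T$ improves this to $C_1\epsilon_1$. By induction the bound holds on $[0,T_1]$.

Now take $\varpi(N)=\jb N^3$ in Proposition \ref{prop:main}(a). The $H^{3,0}$ norm is bounded independently of $T_1$, so Lemma \ref{lem:smooth} continues $u$ to $[0,T]$. Proposition \ref{prop:main} also gives \eqref{eq:bounds} for smooth data in $B_T$.

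Let $\phi_j\in B_T\cap H^{\infty,0}$ converge in $H^{s,0}$, and let $u_j$ be the corresponding solutions. We claim that $(u_j)$ is Cauchy in $C([0,T];H^{s,0})$. By compactness there is a nondecreasing $\sigma(N)\ge1$, tending to infinity and satisfying $\sigma(2N)\le2\sigma(N)$, such that $(\phi_j)$ is bounded in $H^\varpi$ for $\varpi(N)=\jb N^s\sigma(N)$. By Proposition \ref{prop:main}(a), the high-frequency tails of $u_j(t)$ in $H^{s,0}$ are small, uniformly in $j$ and $t$. So it is enough to prove the claim in $H^{-1/2,0}$.

Let $u_j^n$ be the solution with data $1_{|D_x|\le n}\phi_j\in B_T$. For fixed $n$, these solutions are uniformly bounded in $H^{3,0}$. By \eqref{eq:bounds} and Lemma \ref{lem:smooth},
\begin{align*}
\norm{u_j-u_j^n}_{L^\infty\dot H^{-1/2,0}}&\les n^{-1/2}\norm{\phi_j}_{L^2},\\
\norm{u_j^n-u_k^n}_{L^\infty L^2}&\le C_n\norm{\phi_j-\phi_k}_{L^2},
\end{align*}
with $C_n$ independent of $j,k$. Letting first $j,k\to\infty$ and then $n\to\infty$ proves the claim.

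Smooth data are dense in $B_T$, so the claim gives a unique continuous extension of the solution map. The squares $u_j^2$ converge in $C([0,T];L^1)$, so the limit satisfies the Duhamel equation on every sector. Finally, \eqref{eq:bounds} passes to the limit along the approximations $1_{|D_x|\le n}\phi$.
\end{proof}

\end{document}
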